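\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{nothm}{Theorem}
\newtheorem{nocor}[nothm]{Corollary}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemsub}[equation]{Lemma}
\newtheorem{claimsub}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{defnsub}[equation]{Definition}
\newtheorem{exasub}[equation]{Example}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb{Z}}
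\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\CK}{\mathbb{C}_K}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\gs}{\mathfrak{s}}
\newcommand{\gu}{\mathfrak{u}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\vphi}{\varphi}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\title[De Rham representations in geometric families]{De Rham representations in geometric families: a converse to the rigidity theorem}
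\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-adic field, and let $\mu$ be a finite multiset of integers. If one classical fibre of a $p$-adic local system on a connected rigid space over $K$ is de~Rham with Hodge-Tate weights $\mu$, then so is every classical fibre, by a theorem of Liu and Zhu. We prove the converse when $\mu$ has no gap: any finite collection of lattices in de~Rham representations with weights $\mu$ occurs among the fibres of a single $\Zp$-local system on a connected smooth affinoid curve. The converse fails for every $\mu$ with a gap. We deduce that a representation is de~Rham if and only if, after adding powers of the cyclotomic character, it deforms to a sum of such powers. The main step is an existence theorem for admissible Griffiths transverse filtrations over curves.
\end{abstract}

\maketitle
\tableofcontents

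\section{Introduction}\label{sec:intro}
A $\Zp$-local system on a rigid space over a $p$-adic field is a family of Galois representations, one for each classical point, and relative $p$-adic Hodge theory \cite{Bri08, Sch13} is the study of such families. The basic examples are the Tate modules of $p$-divisible groups. For $p>2$, Kim \cite{Kim15} classified $p$-divisible groups over a formally smooth base by Kisin modules with connection. There are now classifications of $p$-divisible groups over much more general bases \cite{ALB23, GM24}, and of crystalline local systems of any weights over smooth bases \cite{DLMS24, GR24}.

These results do not tell us which Galois representations can belong to the same family. For $p$-divisible groups, families are easy to produce, because the Hodge filtration can be moved freely. For other weights the filtration has to satisfy Griffiths transversality, and it has to be admissible at the non-classical points of the base too. The fundamental restriction is the rigidity theorem of Liu and Zhu \cite[Theorem~1.3]{LZ17}: over a geometrically connected base, if one classical fibre is de~Rham, then all classical fibres are de~Rham with the same Hodge-Tate weights.

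In this paper we determine exactly the weights for which this is the only restriction.

Let us state the main results. Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p>0$. (We allow $p=2$ and any ramification.) We say that a multiset of integers $\mu=(\mu_1\leqs\cdots\leqs\mu_n)$ is \emph{gap-free} if $\mu_{j+1}-\mu_j\leqs1$ for all $j$.

\begin{nothm}[Theorem~\ref{thm:main}]\label{thm:intro:main}
Assume that $\mu$ is gap-free. Let $T_1,\dots,T_m$ be Galois-stable lattices in de~Rham representations of $G_K$ with Hodge-Tate weights $\mu$. Then there exist a geometrically connected smooth affinoid curve $Y$ over $K$, a $\Zp$-local system $\LL$ on $Y$, and points $y_1,\dots,y_m\in Y(K)$, such that $\LL_{y_i}\cong T_i$ for each $i$.
\end{nothm}

No relation is assumed among the Newton polygons, the monodromy operators, the inertial types, or the reductions modulo $p$ of the $T_i$. The assumption on $\mu$ cannot be weakened.

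\begin{nothm}[Theorem~\ref{thm:gap}]\label{thm:intro:gap}
Assume that $\mu$ is not gap-free. Then, over a finite unramified extension of $K$, there are two crystalline representations with weights $\mu$ which are not fibres of one $\Zp$-local system on any connected rigid space, for any choice of lattices.
\end{nothm}

A gap can always be filled by adding powers of the cyclotomic character. So Theorem~\ref{thm:intro:main} gives a description of de~Rham representations in which no period ring appears. Let us call a direct sum of representations $\Qp(i)$ a \emph{Tate representation}.

\begin{nocor}[Corollary~\ref{cor:char}]\label{cor:intro}
A $p$-adic representation $V$ of $G_K$ is de~Rham if and only if there are Tate representations $W$ and $W'$ such that $V\oplus W$ and $W'$ are the fibres at two $K$-points of one local system on a connected smooth affinoid curve.
\end{nocor}

The main step is a relative version of the theorem of Fontaine and Rapoport \cite{FR05} on the existence of admissible filtrations. We state it here in a simplified setting. A Griffiths transverse filtration on an $F$-crystal defines a family of vector bundles on the Fargues-Fontaine curve. It is \emph{admissible} at the points where this bundle is trivial, and over this open locus it comes from a $\Qp$-local system.

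\begin{nothm}[Theorem~\ref{thm:oper}]\label{thm:intro:oper}
Let $\XX$ be a connected smooth affine formal curve over $W(k)$ with generic fibre $X$. Let $\cD$ be an $F$-crystal on its special fibre, whose generic Newton polygon lies on or above the polygon of a gap-free $\mu$ and has the same end point. Then the connection on $X$ attached to $\cD$ has a Griffiths transverse filtration of type $\mu$ which is admissible at every Berkovich point not of type~$1$. This filtration may be prescribed at finitely many classical points.
\end{nothm}

Points of type~$1$ are ends of the Berkovich curve, so the admissible locus of such a filtration is connected. This is what we need for Theorem~\ref{thm:intro:main}.

Let us discuss earlier work. The theorem of Liu and Zhu was extended to generalised Hodge-Tate weights by Shimizu \cite{Shi18}. In the other direction, the closest results known to us concern period domains. If $\mu$ is minuscule and the isocrystal is fixed, then there is a universal local system on the admissible locus of a flag variety \cite{RZ96, Har13, KL15}, and this locus is connected by a theorem of Gleason and Louren\c{c}o \cite{GL22}. Their theorem holds for all $\mu$, but for non-minuscule $\mu$ it concerns a diamond, and it does not provide families over rigid spaces. Weakly admissible filtrations are admissible over discretely valued fields by Colmez and Fontaine \cite{CF00}, and Brinon \cite{Bri06} treated imperfect residue fields. This implication fails at general Berkovich points \cite{Har13}. The filtrations that we use come from opers \cite{BD05}; local systems whose de~Rham bundle is an oper were studied for a different purpose by Vanhaecke \cite{Van24}. Finally, $\mu$ is gap-free exactly when the horizontal distribution on the flag variety is bracket-generating. So Theorem~\ref{thm:intro:main} is analogous to the Chow-Rashevskii theorem.

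Let us outline the proof of Theorem~\ref{thm:intro:main}. We first forget the Hodge filtrations, and connect the remaining data by pasting a few explicit curves along annuli. This has to be done without violating Mazur's inequality at any point. We then choose a cyclic vector for the resulting connection, with prescribed jets at the marked points, and filter by its successive derivatives. At a point not of type~$1$ we show that a destabilising subbundle would be horizontal. A horizontal subspace is in general position with respect to our filtration, and so Mazur's inequality prevents it from destabilising. This gives a $\Qp$-local system with the correct fibres. To obtain the correct lattices, we force its monodromy group to be transitive on lattices by inserting some loops and two auxiliary fibres.

The curve $Y$ has bad reduction in general, and we do not classify the deformation classes when $\mu$ has a gap. The proof of Theorem~\ref{thm:intro:gap} combines the theorem of Drinfeld and Kedlaya on slopes \cite{DK17} with results from the preprints \cite{DMY26, Du26, GY24}. The other results do not depend on these preprints.

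In \S\ref{sec:review} we fix the notation and recall some standard facts. In \S\ref{sec:flat} we introduce flat bundles, which play the role of $F$-isocrystals on a rigid curve. We prove Theorem~\ref{thm:intro:oper} in \S\ref{sec:oper}, construct the base curve in \S\ref{sec:link}, and prove Theorem~\ref{thm:intro:main} in \S\ref{sec:lattice}. Weights with a gap are treated in \S\ref{sec:gap}.

\section{Settings and review}\label{sec:review}
\subsection{General convention}
Let $\CK$ be the completion of an algebraic closure $\ol K$ of $K$. The letter $L$ denotes a finite extension of $K$, with residue field $k_L$ and absolute Galois group $G_L$. Rigid spaces are viewed as adic spaces, and a rigid space over $L$ is also viewed as one over $K$. We fix a compatible system $\epsilon$ of primitive $p$-power roots of unity, and set $t:=\log[\epsilon]$.

\subsection{Weights and polygons}\label{subsec:polygons}
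The \emph{weights} of a de~Rham representation $V$ of $G_L$ are the jumps of the filtration on $D_\dR(V)=(V\otimes B_\dR)^{G_L}$, so $\Qp(-1)$ has weight $1$. A filtration has \emph{type} $\mu$ if $\Fil^i$ is a direct summand of rank $d_i:=\#\{j:\mu_j\geqs i\}$ for each $i$.

A \emph{polygon} is a multiset $\nu=(\nu_1\leqs\cdots\leqs\nu_n)$ of rational numbers in which the multiplicity of each element is divisible by its denominator. Let $S_\nu$ denote the standard isocrystal over $\F_p$ with slopes $\nu$. In particular, $S_\mu=\bigoplus\Qp e_j$ with $\vphi(e_j)=p^{\mu_j}e_j$. We write $\nu\preceq\mu$ if
\[
\nu_1+\cdots+\nu_r\geqs\mu_1+\cdots+\mu_r
\]
for all $r$, with equality for $r=n$. Equivalently, $\nu$ and $\mu$ have the same sum and $f_\nu\leqs f_\mu$, where
\begin{equation}\label{eqn:f}
f_\nu(s):=\sum_j\max(\nu_j-s,0),\qquad s\in\mathbb R.
\end{equation}
This relation is preserved by adding the same multiset to both sides.

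\subsection{Review: curves}\label{subsec:curves}
A \emph{curve} is a smooth separated rigid space over $K$ of pure dimension $1$. All our curves $X$ have an associated Berkovich space $|X|$. A point $x\in|X|$ is \emph{of type~$1$} if its completed residue field $\mathscr H(x)$ embeds in $\CK$ over $K$. We use the following facts.
\begin{enumerate}
\item[(C1)] If $X$ is connected then $|X|$ is arcwise connected, and no interior point of an arc is of type~$1$ (\emph{cf.} \cite[\S3.2, \S4.3]{Bk90}). So any subset of $|X|$ which contains all the points not of type~$1$ is connected.
\item[(C2)] A connected quasi-compact curve is either affinoid or projective \cite{FM86}.
\item[(C3)] A classical point with residue field $L$ has a basis of neighbourhoods of the form $\Spa L\langle s\rangle$, in which it is the point $s=0$.
\end{enumerate}

We will paste curves in the following standard way. Let $x\in X$ and $x'\in X'$ be classical points on connected quasi-compact curves, both with residue field $L$, and choose neighbourhoods $\Spa L\langle s\rangle$ and $\Spa L\langle s'\rangle$. Remove the open discs $|s|<|p|$ and $|s'|<|p|$, and identify the annuli $|p|\leqs|s|\leqs1$ and $|p|\leqs|s'|\leqs1$ by $ss'=p$.

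The result is a connected quasi-compact curve. Indeed, each open disc has a single boundary point, so its complement is connected. The only rank~$1$ point of the annulus with a specialisation in the rest of $X$ is the Gauss point of $|s|=1$, and for $X'$ it is the Gauss point of $|s'|=1$. These two points are distinct, so the result is separated by the valuative criterion.

\subsection{Review: the Fargues-Fontaine curve}\label{subsec:FF}
Let $X$ be an analytic adic space over $K$. By a \emph{bundle} $\E$ on $X$ we mean a vector bundle on the relative Fargues-Fontaine curve of $S^\flat$ for each affinoid perfectoid $S\to X$, compatibly with base change. Bundles satisfy descent for the v-topology \cite[Proposition~19.5.3]{SW20}.

The untilt $S$ defines a divisor $\infty$ on the Fargues-Fontaine curve. The completion of $\E$ along $\infty$ is a locally free $\BB_\dR^+$-module $\wh\E$. By Beauville-Laszlo glueing, any $\BB_\dR^+$-lattice in $\wh\E\otimes\BB_\dR$ defines a new bundle, which agrees with $\E$ away from $\infty$. If $X$ is a rigid space, it suffices to give the lattice on the pro-\'etale site of $X$.

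For a point $x$, let $\nu(\E,x)$ be the polygon formed by the negatives of the Harder-Narasimhan slopes of $\E$ at a geometric point over $x$. If $\nu=\nu(\E,x)$, then any subbundle $\sF$ of rank $r$ at this geometric point satisfies
\begin{equation}\label{eqn:HN}
\deg\sF\leqs-(\nu_1+\cdots+\nu_r).
\end{equation}
Let $X$ be an affinoid rigid space. By theorems of Kedlaya and Liu, the locus $X^0$ where $\nu(\E,x)=0$ is open in $|X|$, and $\E|_{X^0}=\VV\otimes\cO$ for a unique $\Qp$-local system $\VV$ on $X^0$. (See \cite[\S8.5]{KL15} or \cite[Theorems~22.2.1, 22.3.1]{SW20}.)

\subsection{Review: lattices in local systems}\label{subsec:dJ}
A $\Qp$-local system $\VV$ on a connected Berkovich space $X$ need not contain a lattice. It corresponds to a continuous representation $V$ of de\thinspace{}Jong's fundamental group $\pi_1(X)$. The sheaf of $\Zp$-lattices in $\VV$ is represented by an \'etale covering space of $X$, whose fibre is the set of lattices in $V$. An \'etale covering space is connected if and only if $\pi_1(X)$ is transitive on its fibre. For any classical point $x$, the representation $\VV_x$ is isomorphic to the pull-back of $V$ along a homomorphism from the Galois group of $x$ to $\pi_1(X)$. For all this, see \cite[Theorems~2.9, 2.10, 4.2]{dJ95b}.

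\section{Flat bundles}\label{sec:flat}
In this section $X$ is either a curve or $\Spa L$.

\subsection{Definition and local description}\label{subsec:local}
Let $(E,\nabla)$ be a vector bundle with connection on $X$, and let $\Fil$ be a Griffiths transverse filtration of $E$ by subbundles. Scholze \cite[Theorem~7.6]{Sch13} showed that
\[
\MM(E,\Fil):=\Fil^0(E\otimes\cO\BB_\dR)^{\nabla=0}
\]
is a $\BB_\dR^+$-local system, and that the functor $\MM$ is fully faithful. For the trivial filtration we obtain $\MM_0(E)=(E\otimes\cO\BB_\dR^+)^{\nabla=0}$. In general, $\MM(E,\Fil)$ is a lattice in $\MM_0(E)\otimes\BB_\dR$.

\begin{defnsub}
A bundle $\E$ on $X$ is \emph{flat} if $\wh\E\cong\MM_0(E)$ for some $(E,\nabla)$. For a Griffiths transverse filtration $\Fil$ on $E$, we then let $\E(\Fil)$ denote the bundle defined by the lattice $\MM(E,\Fil)$.

We say that $\E$ is \emph{constant near} a classical point $x$ if, on some neighbourhood $\Spa L\langle s\rangle$ as in (C3), it is isomorphic to the pull-back of the bundle $\E_x$ on $\Spa L$.
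\end{defnsub}
By full faithfulness, $(E,\nabla)$ is determined by $\E$, and flatness is a local property. These constructions commute with pull-back. In particular, the fibre of $\E(\Fil)$ at a classical point $x$ is $\E_x(\Fil_x)$.

Locally, a curve is of the form $X=\Spa A$ with a \emph{toric coordinate} $T$; i.e., a map to $\Spa K\langle T^{\pm1}\rangle$ which is a composite of rational embeddings and finite \'etale maps \cite[Lemma~5.2]{Sch13}. Let $\wt X$ be the affinoid perfectoid obtained by adjoining $\ol K$ and a system $T^\flat$ of $p$-power roots of $T$. Let $\gamma$ be its automorphism over $X_{\CK}$ with $\gamma(T^\flat)=\epsilon T^\flat$. Set $\partial:=T\frac{d}{dT}$ and $\ell:=\log([T^\flat]/T)$.

Over $\wt X$ we have $\cO\BB_\dR^+=\BB_\dR^+[[\ell]]$ by \cite[Proposition~6.10]{Sch13}. So $a\mapsto\exp(\ell\partial)a$ is a ring homomorphism $\iota:A\to\BB_\dR^+(\wt X)$, and $e\mapsto\exp(\ell\nabla_\partial)e$ induces isomorphisms
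\begin{equation}\label{eqn:lattices}
\begin{aligned}
\MM_0(E)(\wt X)&\cong E\otimes_{A,\iota}\BB_\dR^+(\wt X),\\
\MM(E,\Fil)(\wt X)&\cong\sum_i\Fil^iE\otimes_{A,\iota}t^{-i}\BB_\dR^+(\wt X).
\end{aligned}
\end{equation}
(Griffiths transversality is used for the second one.) Since $\gamma(\ell)=\ell+t$, we have
\begin{equation}\label{eqn:gamma}
\gamma(e\otimes b)\equiv e\otimes\gamma(b)+\nabla_\partial(e)\otimes t\gamma(b)\pmod{t^2}.
\end{equation}

\subsection{Examples}
We will use the following well-known constructions.

\begin{exasub}[$F$-crystals]\label{exa:crystal}
Let $\XX$ be a smooth affine formal curve over $W(k_L)$, and let $X$ be the base change of its generic fibre to $L$. Let $\cD$ be an \emph{$F$-crystal} on the special fibre, by which we mean a crystal of finite locally free modules with a Frobenius quasi-isogeny. For an affinoid perfectoid $\Spa(R,R^+)\to X$, the $\vphi$-module $\cD(A_\cris(R^+))[\frac1p]$ defines a vector bundle on the Fargues-Fontaine curve. This gives a bundle $\E(\cD)$ on $X$. Evaluating $\cD$ by means of the lift $T\mapsto[T^\flat]$ and comparing with (\ref{eqn:lattices}), we see that $\E(\cD)$ is flat, and that $(E,\nabla)$ is the usual connection attached to $\cD$. Similarly, an isocrystal $D$ over $k_L$ defines a flat bundle $\E(D)$ on $\Spa L$.

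Let $x\in\XX(W(k_L))$ have reduction $\bar x$. On the disc of points congruent to $x$ modulo $p$, the map $\Spec R^+/p\to\XX$ factors through $\bar x$. So $\E(\cD)$ is constant near $x$, with fibre $\E(\cD_{\bar x})$. For any $x\in|X|$, the polygon $\nu(\E(\cD),x)$ is the Newton polygon of $\cD$ at the specialisation of $x$. This holds because an $F$-crystal over $\cO_C/p$ is isogenous to a constant one when $C$ is algebraically closed \cite[\S11.1]{FF18}.
\end{exasub}

\begin{exasub}[Monodromy operators]\label{exa:N}
Let $D$ be a $(\vphi,N)$-module over $k_L$, and let $f$ be a unit on $X$, where $X$ is defined over $L$. As $N\vphi=p\vphi N$, a section $b$ of $\BB^{\vphi=p}=H^0(\cO(1))$ acts on the pull-back of $\E(D)$ by $\exp(bN)$. In particular, $\Zp(1)=\Zp t$ acts on it. Let $\E(D,f)$ be the twist of $\E(D)$ by the $\Zp(1)$-torsor of systems $f^\flat$ of $p$-power roots of $f$. The map $\exp(\log([f^\flat]/f)N)$ identifies its completion with $\MM_0(E)$, where $E=D\otimes\cO_X$ and $\nabla=d+N\,df/f$. So $\E(D,f)$ is flat, and its polygon at every point is the Newton polygon of $D$.

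If $|f-1|\leqs|p|$ on $X$, then $\log[f^\flat]$ converges in $\BB^{\vphi=p}$, and trivialises the push-out of our torsor to $\BB^{\vphi=p}$. Applying this to $f/f(x)$, we see that $\E(D,f)$ is constant near every $x\in X(L)$, for any unit $f$.
\end{exasub}

\begin{exasub}[De Rham representations]\label{exa:V}
Let $V$ be a de~Rham representation of $G_L$ with weights $\mu$. The lattice $D_\dR(V)\otimes_LB_\dR^+$ in $V\otimes B_\dR$ defines a flat bundle $\E(V)$ on $\Spa L$. If $\Fil$ is the Hodge filtration, then
\begin{equation}\label{eqn:recover}
\E(V)(\Fil)=V\otimes\cO.
\end{equation}
If $V$ is semistable and $D=D_\st(V)$, then $\E(V)\cong\E(D,p)$; \emph{cf.} \cite[Ch.~10]{FF18}. Indeed, write $B_\st=B_\cris[u]$ with $u=\log([p^\flat]/p)$ and $N=-d/du$. Then $\exp(uN)$ maps $(D\otimes B_\cris)^{\vphi=1}$ isomorphically onto $(D\otimes B_\st)^{\vphi=1,N=0}=V\otimes B_\cris^{\vphi=1}$, and it matches the Galois actions and the lattices.

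Any de~Rham representation is potentially semistable \cite{Ber02}. So the polygon $\nu(V)$ of $\E(V)$ is the usual Newton polygon of $V$, and we have Mazur's inequality $\nu(V)\preceq\mu$.
\end{exasub}

\section{Opers and admissibility}\label{sec:oper}
The goal of this section is the following theorem. It implies Theorem~\ref{thm:intro:oper}, by Example~\ref{exa:crystal} and the semicontinuity of Newton polygons.

\begin{thm}\label{thm:oper}
Assume that $\mu$ is gap-free. Let $\E$ be a flat bundle of rank $n$ on a connected affinoid curve $X=\Spa A$, with connection $(E,\nabla)$. Let $x_1,\dots,x_m$ be distinct classical points, and fix a filtration of type $\mu$ on each fibre $E(x_i)$. Then these filtrations extend to a Griffiths transverse filtration $\Fil$ of type $\mu$ on $E$ with the following property: if $x\in|X|$ is not of type~$1$ and $\nu(\E,x)\preceq\mu$, then $\nu(\E(\Fil),x)=0$.
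\end{thm}

\subsection{Construction of the filtration}\label{subsec:cyclic}
Note that $A$ is a Dedekind domain. Choose a vector field $\xi$ on $X$ which vanishes at none of the $x_i$, and let $\mathfrak m_i$ be the maximal ideal of $x_i$. The $K$-linear map
\[
E/\mathfrak m_i^nE\to E(x_i)^n,\qquad v\mapsto\big(v,\nabla_\xi v,\dots,\nabla_\xi^{n-1}v\big)(x_i)
\]
is injective, since $\nabla_\xi^jv$ is non-zero at $x_i$ when $v$ vanishes there to order exactly $j$. So it is bijective. By the Chinese remainder theorem we can find $v\in E$ such that, for each $i$, the values of $v,\dots,\nabla_\xi^{n-1}v$ at $x_i$ form a basis, and each step of the given filtration is spanned by an initial segment of this basis.

In particular, $v,\dots,\nabla_\xi^{n-1}v$ is a basis of $E\otimes\Frac A$. Let $F_j$ be the intersection of $E$ with the span of the first $j$ of these vectors. Then $F_j$ is a subbundle of rank $j$, and $\nabla F_j\subseteq F_{j+1}\otimes\Omega^1_X$. Over $\Frac A$ we have the oper condition
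\begin{equation}\label{eqn:oper}
F_{j+1}=F_j+\nabla_\xi F_j\qquad(1\leqs j<n),
\end{equation}
which remains true if $\xi$ is multiplied by any non-zero function.

Set $\Fil^iE:=F_{d_i}$, with $d_i$ as in \S\ref{subsec:polygons}. As $\mu$ is gap-free, we have $d_{i-1}\geqs d_i+1$ whenever $0<d_i<n$. So $\Fil$ is Griffiths transverse, and it has the prescribed fibres.

\subsection{The generic disc}\label{subsec:disc}
Fix $x\in|X|$ which is not of type~$1$. Set $H:=\mathscr H(x)$, and let $C$ be a completed algebraic closure of $H$ containing $\ol K$. We replace $X=\Spa A$ by a connected affinoid open subspace containing $x$, on which there are a toric coordinate $T$ and a basis $e_1,\dots,e_n$ of $E$ with $F_j=\langle e_{n-j+1},\dots,e_n\rangle$. Note that $A\to H$ is injective.

The field $H$ is finite over the closure of $K(T(x))$, so $T(x)\notin\CK$. Thus $\rho:=\inf_{a\in\ol K}|T(x)-a|$ is positive. The map $A\to C$ defines a classical point of $X_C$. Let $\DD=\Spa B$ be a connected rational neighbourhood of it on which $|T-T(x)|<\rho$. (This is Dwork's generic disc.) On $\DD$ we have $|T-a|=|T(x)-a|$ for all $a\in\ol K$. So $|\DD|$ maps into the fibre of $T$ through $x$. This fibre is finite and $\DD$ is connected, so all of $|\DD|$ maps to $x$.

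It follows that each non-zero element of $A$ has constant non-zero absolute value on $\DD$. Hence $A\to B$ extends to a map $H\to B$, which is isometric for the supremum norm. In other words, $\DD\to X$ factors through $\Spa H$. We extend $\partial=T\frac d{dT}$ to a $C$-linear derivation of $B$, and extend $\nabla_\partial$ to $E\otimes_AB$.

\begin{lemsub}\label{lem:horizontal}
Let $\sF$ be a subbundle of the pull-back of $\E$ to $\Spa C$, which is stable under the absolute Galois group $G_H$ of $H$. Then the fibre of $\sF$ at $\infty$ is $W_0\otimes_HC$ for a subspace $W_0\subseteq E\otimes_AH$, and $W_0\otimes_HB$ is stable under $\nabla_\partial$.
\end{lemsub}
\begin{proof}
The fibre of $\sF$ at $\infty$ is a $G_H$-invariant $C$-point of a Grassmannian of $E\otimes_AH$. It is defined over $H$, since $C^{G_H}=H$ by the Ax-Sen-Tate theorem. This gives $W_0$.

The map $\Spd C\to\Spd H$ is a $G_H$-torsor. The two pull-backs of $\sF$ to $\Spd C\times G_H$ agree at each geometric point, so they agree. Hence $\sF$ descends to $\Spd H$, and we may pull it back to $\DD$.

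Let $\wt\DD=\Spa\wt B$ be the pull-back of $\wt X\to X_{\CK}$ to $\DD$. By \cite[Lemma~4.5]{Sch13}, we have
\[
\wt B=B\wh\otimes_{C\langle T^{\pm1}\rangle}C\langle T^{\pm1/p^\infty}\rangle.
\]
The operator $\gamma-1$ has a continuous $C\langle T^{\pm1}\rangle$-linear inverse on the closed span of the non-integral powers of $T$. So $\wt B=B\oplus(\gamma-1)\wt B$. Let $\pi:\wt B\to B$ be the projection, which is $B$-linear. For $h\in B$ with a lift $\tilde h\in\BB_\dR^+(\wt\DD)$, set
\[
\delta(h):=\pi\big(t^{-1}(\gamma-1)\tilde h\bmod t\big).
\]
This does not depend on the lift, and $\delta$ is a derivation of $B$. It kills $C$, whose elements have $\gamma$-invariant lifts in $B_\dR^+(C)$. The lift $[T^\flat]$ shows that $\delta(T)=T$. So $\delta-\partial$ kills $C[T]$. As $T$ is \'etale, we have $B=C[T]+\mathfrak m^j$ for each maximal ideal $\mathfrak m$ and each $j$. So the image of $\delta-\partial$ lies in $\bigcap_j\mathfrak m^{j-1}=0$; i.e., $\delta=\partial$.

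Now $W:=\wh\sF(\wt\DD)$ is a $\gamma$-stable direct summand of $E\otimes_{A,\iota}\BB_\dR^+(\wt\DD)$, with $W/tW=W_0\otimes_H\wt B$. Let $w=\sum e_j\otimes h_j\in W_0$, and lift it to $\tilde w=\sum e_j\otimes\tilde h_j\in W$. Then $(\gamma-1)\tilde w$ lies in $W$ and is divisible by $t$, so it lies in $tW$. By (\ref{eqn:gamma}), this means that
\[
\sum_j\nabla_\partial(e_j)\otimes h_j+\sum_je_j\otimes\big(t^{-1}(\gamma-1)\tilde h_j\bmod t\big)\in W_0\otimes_H\wt B.
\]
Applying $\pi$, we obtain $\nabla_\partial(w)\in W_0\otimes_HB$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:oper}}
We keep the notation of \S\ref{subsec:disc}, and assume that $\nu:=\nu(\E,x)\preceq\mu$. Choose a lift of $\Spa C\to X$ to $\wt X$. By (\ref{eqn:lattices}), the completions of $\E$ and $\E(\Fil)$ at this point are
\[
\Lambda=\bigoplus_jB_\dR^+(C)\,e_j\quad\text{and}\quad\Lambda'=\bigoplus_jB_\dR^+(C)\,t^{-\mu_j}e_j.
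\]
In particular, $\E(\Fil)$ has degree $\sum\mu_j-\sum\nu_j=0$. Suppose that it is not semistable. Let $\sF'$ be the first step of its Harder-Narasimhan filtration. It has positive degree, and its rank $r$ satisfies $0<r<n$. Let $\sF$ be the subbundle of $\E$ which agrees with $\sF'$ away from $\infty$. Both are $G_H$-stable by uniqueness, so Lemma~\ref{lem:horizontal} gives a subspace $W_0$ of dimension $r$.

\begin{claimsub}\label{clm:transversal}
We have $W_0\cap(F_{n-r}\otimes_AH)=0$.
\end{claimsub}
To see this, we extend scalars to $\Frac B$. Then $\nabla_\partial$ acts on the quotient $\ol E$ of $E$ by $W_0$. By (\ref{eqn:oper}), the images $\ol F_j$ of $F_j$ satisfy $\ol F_{j+1}=\ol F_j+\nabla_\partial\ol F_j$ for $j\geqs1$. So if $\ol F_1=0$, or if $\ol F_{j+1}=\ol F_j$, then the sequence is constant from that point on. But $\ol F_n=\ol E$ has dimension $n-r>0$. So $\dim\ol F_j=j$ for $j\leqs n-r$, which proves the claim.

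Let $\omega=\sum_Ic_Ie_I$ be a generator of the line $\bigwedge^r\wh\sF\subseteq\bigwedge^r\Lambda$, where $I$ runs over the $r$-element subsets of $\{1,\dots,n\}$. By Claim~\ref{clm:transversal}, $c_I$ is a unit for $I=\{1,\dots,r\}$. The element $t^{-a}\omega$ lies in $\bigwedge^r\Lambda'$ if and only if $a\leqs\mathrm{ord}_t(c_I)+\sum_{j\in I}\mu_j$ for all $I$. The largest such $a$ is therefore $\mu_1+\cdots+\mu_r$. By (\ref{eqn:HN}) we obtain
\[
\deg\sF'=\deg\sF+(\mu_1+\cdots+\mu_r)\leqs\sum_{j\leqs r}(\mu_j-\nu_j)\leqs0,
\]
which is a contradiction. \qed

\section{Construction of the base curve}\label{sec:link}
Throughout this section we assume that $\mu$ is gap-free. We say that a bundle $\E$ on $X$ is \emph{$\mu$-bounded} if $\nu(\E,x)\preceq\mu$ for all $x\in|X|$. Let $\Delta$ be the group of automorphisms of the isocrystal $S_\mu$ which preserve $\bigoplus\Z[\frac1p]e_j$. It is a product of groups $\GL_h(\Z[\frac1p])$, so it is finitely generated.

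\begin{prop}\label{prop:base}
For $i=1,\dots,m$, let $V_i$ be a de~Rham representation of $G_{L_i}$ with weights $\mu$, where $L_i$ is a finite extension of $K$. Then there exist a connected affinoid curve $X$ over $K$ and a $\mu$-bounded flat bundle $\E$ on $X$ with the following properties:
\begin{enumerate}
\item there are distinct classical points $x_i$ with residue field $L_i$, such that $\E_{x_i}\cong\E(V_i)$;
\item\label{prop:base:loops} there are an affinoid open subspace $Z\subseteq X$, a connected topological Galois covering $\wt Z\to Z$ with group $\Phi$, and a surjection $\Phi\to\Delta$, such that $\E|_Z$ is the twist of $\E(S_\mu)$ by this covering.
\end{enumerate}
\end{prop}
We prove this in \S\ref{subsec:PfBase}, after some preparation.

\subsection{Moves between polygons}
Suppose that a polygon contains $h$ copies of $\lambda$, where $h\lambda\in\Z$. An \emph{elementary move} replaces them by one of the following:
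\begin{enumerate}
\item[(i)] $h$ integers with sum $h\lambda$, each equal to $\lfloor\lambda\rfloor$ or $\lceil\lambda\rceil$, where $\lambda\notin\Z$;
\item[(ii)] $h$ consecutive integers with mean $\lambda$, if these exist.
\end{enumerate}

\begin{lemsub}\label{lem:moves}
Any polygon $\nu\preceq\mu$ can be joined to $\mu$ by elementary moves and their inverses, passing only through polygons $\preceq\mu$.
\end{lemsub}
\begin{proof}
We argue for all gap-free $\mu$ at once, by induction on the width $\mu_n-\mu_1$. If the width is $0$ then $\nu=\mu$.

A move of type (i) does not change the values at integers of the function $f_\nu$ in (\ref{eqn:f}). As $f_\nu$ is convex and $f_\mu$ is linear between consecutive integers, such a move preserves the relation $\nu\preceq\mu$. So we may assume that $\nu$ consists of integers.

Suppose that $\nu\ne\mu$. The function $g:=f_\mu-f_\nu$ on $\Z$ is non-negative and non-zero, and it vanishes for $s\leqs\mu_1$ and for $s\geqs\mu_n$. Let $[a,b]$ be a maximal interval of integers on which $g$ takes its maximum, so $\mu_1<a\leqs b<\mu_n$. The multiplicity of $s$ in $\nu$ is the second difference of $f_\nu$ at $s$. Hence
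\[
\mathrm{mult}_\nu(s)=\mathrm{mult}_\mu(s)+\big(g(s)-g(s-1)\big)+\big(g(s)-g(s+1)\big).
\]
As $\mu$ is gap-free, $\nu$ contains the multiset $\sigma':=\{a,a+1,\dots,b\}\sqcup\{a,b\}$. Set $\sigma:=\{a-1,a,\dots,b+1\}$. Both have $h=b-a+3$ elements and mean $\lambda=(a+b)/2$, and $\sigma'\preceq\sigma$.

The multiset $\sigma'$ is gap-free and has smaller width than $\mu$. So by induction it is joined to $(\lambda,\dots,\lambda)$ through polygons $\preceq\sigma'$. A move of type (ii) then leads to $\sigma$. Thus $\nu$ is joined, through polygons $\preceq\nu^+$, to the polygon $\nu^+$ obtained by replacing $\sigma'$ with $\sigma$. On $\Z$, the difference $f_{\nu^+}-f_\nu$ is the characteristic function of $[a,b]$. So $\nu^+\preceq\mu$, and $\sum_sg(s)$ has decreased. After finitely many such steps we reach $\mu$.
\end{proof}

\subsection{Links}
A \emph{link} over $L$ is a connected affinoid curve $X$ over $L$, with a $\mu$-bounded flat bundle $\E$ and two distinct points $x,x'\in X(L)$ near which $\E$ is constant. We say that it joins $\E_x$ and $\E_{x'}$. A link is geometrically connected, so it remains a link over any finite extension of $L$. Two flat bundles on $\Spa L$ are \emph{linked} if they are joined by a finite chain of links over some finite extension of $L$. This is an equivalence relation.

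\begin{lemsub}\label{lem:forms}
If $D$ is an isocrystal over $k_L$ with Newton polygon $\nu\preceq\mu$, then $\E(D)$ is linked to $\E(S_\nu)$.
\end{lemsub}
\begin{proof}
Let $J$ be the automorphism group of $S_\nu$ over $\bar k$. Enlarging $L$, we may assume that all its elements are defined over $k_L$. By the Dieudonn\'e-Manin theorem, $D$ is then the twist of $S_\nu$ by a continuous homomorphism $c:\Gal(\bar k/k_L)\to J$. Fix a $W(k_L)$-lattice $M$ in $S_\nu\otimes W(k_L)$. Enlarging $L$ again, we may assume that $c$ takes values in the pro-$p$ group $P:=J\cap(1+p\End M)$.

There is a continuous homomorphism $\pi_1(\mathbb A^1_{k_L})\to P$ which is trivial at the point $0$ and equal to $c$ at the point $1$. Indeed, $P$ is the limit of a tower of central extensions by $\Z/p$, and we construct the homomorphism step by step. A lift to the next step exists since $H^2(\mathbb A^1_{k_L},\Z/p)=0$. Its restrictions to $0$ and $1$ differ from the required ones by two classes in $H^1(k_L,\Z/p)$. We correct both by the Artin-Schreier class of a polynomial of degree at most $1$.

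Twisting the constant crystal $M$ by this homomorphism (by finite \'etale descent modulo each power of $p$), we obtain an $F$-crystal on $\mathbb A^1_{k_L}$. Its Newton polygon is $\nu$ everywhere, and its isocrystals at $0$ and $1$ are $S_\nu$ and $D$. Now apply Example~\ref{exa:crystal}.
\end{proof}

\begin{lemsub}\label{lem:jump}
If $\nu'\preceq\mu$ is obtained from $\nu$ by an elementary move, then $\E(S_\nu)$ is linked to $\E(S_{\nu'})$.
\end{lemsub}
\begin{proof}
We first recall that for $0<d<h$ there is a $p$-divisible group of height $h$ and dimension $d$ over a geometrically connected smooth affine curve over a finite field, which has an isoclinic fibre and an ordinary fibre.

To see this, take an imaginary quadratic field $\mathcal K$ in which $p=\mathfrak p\bar{\mathfrak p}$ splits, and a totally real field $\mathcal F$ of degree $h$ in which $p$ is inert. Consider a moduli scheme of abelian $h$-folds $\mathcal A$ with an $\cO_{\mathcal K}$-action of signature $(d,h-d)$, a prime-to-$p$ polarisation, and a level structure \cite[\S5]{Kot92}. We choose it to contain an abelian variety with complex multiplication by the ring of integers of $\mathcal{KF}$. (The Riemann form of such a variety can be scaled to be perfect at $p$, since $p$ is inert in $\mathcal F$ and unramified in $\mathcal{KF}$.) We label $\mathfrak p$ so that $\mathcal A[\mathfrak p^\infty]$ has dimension $d$. At the reduction of the CM point, $\mathcal A[\mathfrak p^\infty]$ is isoclinic, as the field $\mathcal F\otimes\Qp$ of degree $h$ acts on its isocrystal. By the Serre-Tate theorem, the completed local ring at this point is its universal deformation ring. So the point lies in the closure of the ordinary locus \cite[Theorem~2.1]{Oor01}. It remains to take a curve through this point which meets the ordinary locus, and to normalise it.

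Let $\cD_{h,d}$ be the contravariant Dieudonn\'e crystal of this $p$-divisible group. For a move of type (i), take $\cD_{h,d}$ with $d=h(\lambda-\lfloor\lambda\rfloor)$. For a move of type (ii), take $\mathrm{Sym}^{h-1}\cD_{2,1}$. Multiply the Frobenius by a suitable power of $p$, and add a constant $F$-crystal for the slopes not involved in the move. We obtain an $F$-crystal whose Newton polygons are all $\preceq\nu'$, and include both $\nu$ and $\nu'$ at closed points. We enlarge $L$ so that the curve and these two points are defined over $k_L$, and lift them to $W(k_L)$. The lemma now follows from Example~\ref{exa:crystal} and Lemma~\ref{lem:forms}.
\end{proof}

\begin{lemsub}\label{lem:linked}
If $V$ is a de~Rham representation of $G_L$ with weights $\mu$, then $\E(V)$ is linked to $\E(S_\mu)$.
\end{lemsub}
\begin{proof}
Enlarging $L$, we may assume that $V$ is semistable. Then $\E(V)\cong\E(D,p)$, where $D$ has Newton polygon $\nu\preceq\mu$ (Example~\ref{exa:V}). By Example~\ref{exa:N}, the bundle $\E(D,T)$ on the annulus $|p|\leqs|T|\leqs1$ is a link joining $\E(D,p)$ and $\E(D,1)=\E(D)$. By Lemma~\ref{lem:forms}, $\E(D)$ is linked to $\E(S_\nu)$. By Lemmas~\ref{lem:moves} and \ref{lem:jump}, $\E(S_\nu)$ is linked to $\E(S_\mu)$.
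\end{proof}

\subsection{Proof of Proposition~\ref{prop:base}}\label{subsec:PfBase}
By Lemma~\ref{lem:linked}, we can choose $L$ containing all the $L_i$, over which each $\E(V_i)$ is joined to $\E(S_\mu)$ by a chain of links.

Choose a Mumford curve $Z_0=\Omega/\Phi$ over $L$ \cite{Mum72}, whose genus is so large that the free group $\Phi$ surjects onto $\Delta$. We equip $Z_0$ with the twist of $\E(S_\mu)$ by the topological covering $\Omega\to Z_0$. This bundle is locally isomorphic to $\E(S_\mu)$, so it is flat, $\mu$-bounded, and constant near each classical point. Enlarging $L$, we choose distinct points $z_1,\dots,z_m\in Z_0(L)$.

Let $X_i$ be the closed unit disc over $L_i$, equipped with the pull-back of $\E(V_i)$, and let $x_i$ be its origin. By the primitive element theorem, $X_i$ has a classical point $x_i'\ne x_i$ with residue field $L$. The fibre at $x_i'$ is joined to the fibre at $z_i$ by a chain of links over $L$.

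We now paste $X_i$, the links in this chain, and $Z_0$ in succession as in \S\ref{subsec:curves}, for each $i$. We use pairwise disjoint discs which do not contain the $x_i$, and on which the bundles are constant. On each annulus the two bundles are pull-backs of the same bundle on $\Spa L$, so they glue. We obtain a $\mu$-bounded flat bundle $\E$ on a connected quasi-compact curve $X$ over $K$. If $X$ is projective, we remove one more small open disc from $X_1$, away from $x_1$ and the annulus. So $X$ is affinoid by (C2).

Let $Z\subseteq X$ be the complement in $Z_0$ of the $m$ open discs that were removed. Its preimage $\wt Z\subseteq\Omega$ is the complement of a locally finite family of disjoint open discs. Each of these has a single boundary point, so $\wt Z$ is connected. \qed

\section{Galois-stable lattices}\label{sec:lattice}
In this section we prove the main theorem.

\begin{thm}\label{thm:main}
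Assume that $\mu$ is gap-free. For $i=1,\dots,m$, let $T_i$ be a $G_K$-stable lattice in a de~Rham representation $V_i$ of $G_K$ with weights $\mu$. Then there exist a geometrically connected affinoid curve $Y$ over $K$, a $\Zp$-local system $\LL$ on $Y$, and distinct points $y_i\in Y(K)$, such that $\LL_{y_i}\cong T_i$.
\end{thm}

\subsection{Two auxiliary representations}
Assume for the moment that the $\mu_j$ are not all equal, so $n\geqs2$. Let $F$ be the unramified extension of $\Qp$ of degree $n$. Choose $L$ containing $F$, with $[L:\Qp]\geqs n^2$.

\begin{lemsub}\label{lem:aux}
There exist de~Rham representations $U_1$ and $U_2$ of $G_L$ with weights $\mu$, such that:
\begin{enumerate}
\item the Lie algebra of the image of $G_L$ in $\GL(U_1)$ contains $\Hom(U_1/U',U')$ for some subspace $0\ne U'\ne U_1$;
\item $U_2$ contains a stable lattice whose reduction modulo $p$ is irreducible.
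\end{enumerate}
\end{lemsub}
\begin{proof}
Let $h$ be the multiplicity of $\mu_1$. Set $U':=\Qp(-\mu_1)^h$ and $U'':=\bigoplus_{j>h}\Qp(-\mu_j)$. An extension of $U''$ by $U'$ is given by $h(n-h)$ classes, each in some $H^1(L,\Qp(i))$ with $i\geqs1$. For $i\geqs1$ the Bloch-Kato exponential $L\to H^1(L,\Qp(i))$ is injective, since $D_\cris(\Qp(i))^{\vphi=1}=0$, and its image consists of crystalline classes. So there is a crystalline extension $U_1$ for which the classes with any given $i$ are linearly independent over $\Qp$.

Set $L_\infty:=L(\zeta_{p^\infty})$. The Galois group of $L_\infty$ acts on $U_1$ through a homomorphism to $\Hom(U'',U')$, whose image spans a $G_L$-stable subspace. If this subspace were proper, it would be killed by a non-zero equivariant map to some $\Qp(i)$. A non-trivial linear combination of our classes would then vanish over $L_\infty$. This is impossible, as $H^1(\Gal(L_\infty/L),\Qp(i))=0$. This proves (1).

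Let $\chi:G_L\to\cO_F^\times$ be the restriction of a Lubin-Tate character of $F$, and let $\tau$ be the Frobenius of $F$. Set
\begin{equation}\label{eqn:psi}
\psi:=\prod_{j=1}^n(\tau^j\circ\chi)^{-\mu_j}.
\end{equation}
Then $F(\psi)$ is an $n$-dimensional crystalline representation over $\Qp$ with weights $\mu$. Let $\eta:G_L\to\cO_F^\times$ be the tame character of order $p^n-1$ attached to a uniformiser of $L$, and let $[\bar\psi]$ be the Teichm\"uller lift of the reduction of $\psi$. The character $\psi':=\psi[\bar\psi]^{-1}\eta$ differs from $\psi$ by a character of finite order, and its reduction surjects onto $\F_{p^n}^\times$. So $U_2:=F(\psi')$ satisfies (2).
\end{proof}

\begin{lemsub}\label{lem:group}
Let $V$ be an $n$-dimensional $\Qp$-vector space, and let $\Gamma\subseteq\GL(V)$ be a closed subgroup with $\mathrm{ord}_p(\det\Gamma)=\Z$. Assume that $\Gamma$ contains the images of $G_L$ under some identifications $U_1\cong V$ and $U_2\cong V$. Then $\Gamma$ is transitive on the lattices in $V$.
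\end{lemsub}
\begin{proof}
It suffices to show that $\Gamma_1:=\Gamma\cap\SL(V)$ is equal to $\SL(V)$.

Let us first show that $\Gamma_1$ is open in $\SL(V)$. Let $\mathfrak g$ be the Lie algebra of $\Gamma$. The group $\Gamma$ acts irreducibly because of $U_2$, and it preserves the socle of the $\mathfrak g$-module $V$. So $V$ is a semisimple $\mathfrak g$-module. Therefore $\gs:=[\mathfrak g,\mathfrak g]$ is semisimple, it contains all the nilpotent endomorphisms in $\mathfrak g$, and the trace form of $\End V$ is non-degenerate on it. Because of $U_1$, the algebra $\gs$ contains $\gu:=\Hom(V/V',V')$ for some $0\ne V'\ne V$.

Let $y\in\gs^\perp$. Then $y$ lies in $\gu^\perp$, which is the stabiliser of $V'$. So $[y,\gu]\subseteq\gu\cap\gs^\perp=0$. This means that $y$ acts on $V'$ and on $V/V'$ by the same scalar; i.e., $y\in\Qp+\gu$. As $\Qp\subseteq\gs^\perp$ and $\gu\cap\gs^\perp=0$, we obtain $\gs^\perp=\Qp$. Hence $\gs=\mathfrak{sl}(V)$, and $\Gamma_1$ is open.

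By a theorem of Tits \cite{Pra82}, a proper open subgroup of $\SL(V)$ is compact. Suppose that $\Gamma_1$ is compact. Then its $\Zp$-span is a lattice in $\End V$, which is stable under conjugation by $\Gamma$. So $\Gamma$ is bounded modulo scalars, and $\Gamma_0:=\{g\in\Gamma:\det g\in\Zp^\times\}$ is compact. Thus $\Gamma_0$ fixes a lattice $M$. Because of $U_2$, the only lattices that it fixes are the $p^jM$. As $\Gamma$ normalises $\Gamma_0$, it permutes these lattices. So $\mathrm{ord}_p(\det\Gamma)\subseteq n\Z$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We apply Proposition~\ref{prop:base} to $V_1,\dots,V_m$, together with $U_1$ and $U_2$ if the $\mu_j$ are not all equal. This gives $X$, $\E$, marked points including $x_1,\dots,x_m\in X(K)$, and $\wt Z\to Z$. We then apply Theorem~\ref{thm:oper}, prescribing the Hodge filtration at each marked point. Let $X^0$ be the locus where $\nu(\E(\Fil),x)=0$, and write $\E(\Fil)|_{X^0}=\VV\otimes\cO$ as in \S\ref{subsec:FF}.

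By (\ref{eqn:recover}), $X^0$ contains the marked points, and the fibres of $\VV$ there are the given representations. As $\E$ is $\mu$-bounded, $X^0$ also contains all the points not of type~$1$. So $X^0$ is connected by (C1). For the same reason, $Z^0:=Z\cap X^0$ and its preimage in $\wt Z$ are connected. Hence $\pi_1(Z^0)$ surjects onto $\Phi$, and so onto $\Delta$.

\begin{claimsub}\label{clm:transitive}
The group $\pi_1(X^0)$ is transitive on the lattices in a geometric fibre of $\VV$.
\end{claimsub}
Suppose first that all the $\mu_j$ are equal to $a$. Then $\VV|_{Z^0}$ is the tensor product of $\Qp(-a)$ with the local system given by the surjection $\pi_1(Z^0)\to\Delta=\GL_n(\Z[\frac1p])$. The claim follows, as $\GL_n(\Z[\frac1p])$ is transitive on the lattices in $\Qp^n$.

Otherwise, let $\Gamma$ be the closure of the image of $\pi_1(X^0)$. It has the same orbits on lattices as $\pi_1(X^0)$. By (\ref{eqn:lattices}), $\det\E(\Fil)$ is the twist of $\det\E$ by the divisor $(\sum\mu_j)\infty$. So $\det\VV|_{Z^0}$ is the tensor product of $\Qp(-\sum\mu_j)$ with the character $\pi_1(Z^0)\to\Delta\xrightarrow{\det}\Qp^\times$. It follows that $\mathrm{ord}_p(\det\Gamma)=\Z$. Now the claim follows from Lemma~\ref{lem:group}.

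Let $Y'\to X^0$ be the \'etale covering space of lattices in $\VV$, and let $\LL$ be the universal lattice on it. By Claim~\ref{clm:transitive}, $Y'$ is a connected curve. Each $T_i\subset\VV_{x_i}$ is $G_K$-stable, so it defines a point $y_i\in Y'(K)$ with $\LL_{y_i}\cong T_i$.

Joining the $y_i$ by finite chains of connected affinoid open subspaces, we obtain a connected quasi-compact open subspace $Y\subseteq Y'$ containing them all. It is not projective, as it is \'etale over the affinoid $X$. So $Y$ is affinoid by (C2). It is geometrically connected because it has a $K$-point. \qed

\begin{cor}\label{cor:char}
A $p$-adic representation $V$ of $G_K$ is de~Rham if and only if there exist Tate representations $W$ and $W'$, a $\Zp$-local system $\LL$ on a connected affinoid curve $Y$, and points $y,y'\in Y(K)$, such that $\LL_y[\frac1p]\cong V\oplus W$ and $\LL_{y'}[\frac1p]\cong W'$.
\end{cor}
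\begin{proof}
If $V$ is de~Rham, we choose $W$ so that the weights of $V\oplus W$ are gap-free. Let $W'$ be the Tate representation with these weights, and apply Theorem~\ref{thm:main}. Conversely, given such data, $V\oplus W$ is de~Rham by \cite[Theorem~1.3]{LZ17}, and hence so is $V$.
\end{proof}

\section{Weights with a gap}\label{sec:gap}
In this section we assume that $\mu_{r+1}\geqs\mu_r+2$ for some $r$. We say that a polygon $\nu\preceq\mu$ \emph{touches $\mu$} if $\nu_1+\cdots+\nu_r=\mu_1+\cdots+\mu_r$.

\begin{thm}\label{thm:gap}
Let $\LL$ be a $\Zp$-local system on a connected rigid space $X$ over $K$, whose classical fibres are de~Rham with weights $\mu$. If the Newton polygon of one classical fibre touches $\mu$, then the same holds for every classical fibre.
\end{thm}
This implies Theorem~\ref{thm:intro:gap}, by \cite[Theorem~1.3]{LZ17}. Indeed, the Newton polygon of $\bigoplus_j\Qp(-\mu_j)$ is $\mu$. On the other hand, the crystalline representation $F(\psi)$ in (\ref{eqn:psi}) is defined over the compositum $KF$. It is isoclinic, since a field of degree $n$ acts on it, so its Newton polygon does not touch $\mu$.

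\subsection{Review: monodromy theorems and slopes}
We use the following results.
\begin{enumerate}
\item[(M1)] Let $\LL$ be a de~Rham local system on a curve. Then each point has an open neighbourhood with a finite \'etale cover on which all the classical fibres of $\LL$ are semistable. (See \cite[Theorem~5.1]{DMY26} or \cite[Theorem~1.4]{Du26}.)
\item[(M2)] Let $\LL$ be a $\Zp$-local system on the generic fibre of a semistable formal scheme. If all its classical fibres are semistable, then $\LL$ is associated with a log $F$-isocrystal on the special fibre \cite[Theorem~1.1]{GY24}.
\item[(M3)] Consecutive generic slopes of an indecomposable convergent $F$-isocrystal on a smooth irreducible variety over $k$ differ by at most $1$ \cite[Theorem~1.1.5]{DK17}.
\item[(M4)] On a smooth curve over $k$, the restriction of log $F$-isocrystals to the complement of the boundary is fully faithful. (Combine \cite[Theorem~6.4.5]{Ked07} and \cite[Theorem~2.2.2]{DK17}.)
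\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:gap}}
Newton polygons do not change under finite extension of the base field. Any two classical points of $X$ can be joined, after such an extension, by a chain of images of connected affinoid curves \cite[\S6.1]{dJ95a}, which we may normalise. So we may assume that $X$ is a connected affinoid curve, and then $\LL$ is de~Rham by \cite{LZ17}.

\'Etale maps are open, and two open subsets that meet have a classical point in common. So by (M1) we may assume that all the classical fibres are semistable. Enlarging $K$, we may also assume that $X$ has a strictly semistable formal model $\XX$. Let $\cD$ be the log $F$-isocrystal given by (M2). The Newton polygon of $\LL_x$ is that of $\cD$ at the specialisation of $x$, and each closed point of the special fibre is such a specialisation. In particular, all the Newton polygons of $\cD$ are $\preceq\mu$.

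The special fibre is connected. So it suffices to show, for a closed point $z$ on an irreducible component $Z$, that the polygon at $z$ touches $\mu$ if and only if the generic polygon $\nu$ of $Z$ does. This assertion is Zariski local on $Z$. Locally, the log structure of $Z$ is the sum of the one given by the nodes and the one of a log point. Forgetting the monodromy operator of the latter, we view $\cD|_Z$ as a log $F$-isocrystal on $Z$ with boundary at the nodes.

If the polygon at $z$ touches $\mu$, then so does $\nu$, since $\nu$ lies between them by semicontinuity. Conversely, suppose that $\nu$ touches $\mu$. As $\nu\preceq\mu$, we have $\nu_r\leqs\mu_r$ and $\nu_{r+1}\geqs\mu_{r+1}$. So $\nu_{r+1}-\nu_r\geqs2$. By (M3), away from the nodes $\cD|_Z$ has a direct summand $\cD'$ with generic slopes $\nu_1,\dots,\nu_r$. By (M4), the corresponding projector extends over the nodes. The slope of $\det\cD'$ is constant on $Z$, so some $r$ of the slopes of $\cD$ at $z$ have sum $\mu_1+\cdots+\mu_r$. The polygon at $z$ is $\preceq\mu$, so it touches $\mu$. \qed

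\begin{thebibliography}{DLMS24}

\bibitem[ALB23]{ALB23}
J.~Ansch\"utz and A.-C. Le~Bras, \emph{Prismatic Dieudonn\'e theory}, Forum Math. Pi \textbf{11} (2023), e2.

\bibitem[BD05]{BD05}
A.~Beilinson and V.~Drinfeld, \emph{Opers}, Preprint, arXiv:math/0501398 (2005).

\bibitem[Ber02]{Ber02}
L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. \textbf{148} (2002), 219--284.

\bibitem[Bk90]{Bk90}
V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Mathematical Surveys and Monographs, vol.~33, Amer. Math. Soc., 1990.

\bibitem[Bri06]{Bri06}
O.~Brinon, \emph{Repr\'esentations cristallines dans le cas d'un corps r\'esiduel imparfait}, Ann. Inst. Fourier \textbf{56} (2006), 919--999.

\bibitem[Bri08]{Bri08}
O.~Brinon, \emph{Repr\'esentations $p$-adiques cristallines et de de Rham dans le cas relatif}, M\'em. Soc. Math. Fr. \textbf{112} (2008).

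\bibitem[CF00]{CF00}
P.~Colmez and J.-M. Fontaine, \emph{Construction des repr\'esentations $p$-adiques semi-stables}, Invent. Math. \textbf{140} (2000), 1--43.

\bibitem[dJ95a]{dJ95a}
A.~J. de~Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES \textbf{82} (1995), 5--96.

\bibitem[dJ95b]{dJ95b}
A.~J. de~Jong, \emph{\'Etale fundamental groups of non-Archimedean analytic spaces}, Compositio Math. \textbf{97} (1995), 89--118.

\bibitem[DK17]{DK17}
V.~Drinfeld and K.~S. Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. \textbf{13} (2017), 131--192.

\bibitem[DLMS24]{DLMS24}
H.~Du, T.~Liu, Y.~S. Moon, and K.~Shimizu, \emph{Completed prismatic $F$-crystals and crystalline $\Zp$-local systems}, Compos. Math. \textbf{160} (2024), 1101--1166.

\bibitem[DMY26]{DMY26}
H.~Diao, Y.~S. Moon, and Z.~Yao, \emph{A $p$-adic monodromy theorem for curves}, Preprint, arXiv:2609.11106 (2026).

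\bibitem[Du26]{Du26}
H.~Du, \emph{$p$-adic Hodge theory of de Rham local systems, II: semistable reduction theorem and monodromy}, Preprint, arXiv:2612.02411 (2026).

\bibitem[FF18]{FF18}
L.~Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[FM86]{FM86}
J.~Fresnel and M.~Matignon, \emph{Sur les espaces analytiques quasi-compacts de dimension $1$ sur un corps valu\'e complet ultram\'etrique}, Ann. Mat. Pura Appl. \textbf{145} (1986), 159--210.

\bibitem[FR05]{FR05}
J.-M. Fontaine and M.~Rapoport, \emph{Existence de filtrations admissibles sur des isocristaux}, Bull. Soc. Math. France \textbf{133} (2005), 73--86.

\bibitem[GL22]{GL22}
I.~Gleason and J.~Louren\c{c}o, \emph{On the connectedness of $p$-adic period domains}, Preprint, arXiv:2210.08625 (2022).

\bibitem[GM24]{GM24}
Z.~Gardner and K.~Madapusi, \emph{An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups}, Preprint, arXiv:2412.10226 (2024).

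\bibitem[GR24]{GR24}
H.~Guo and E.~Reinecke, \emph{A prismatic approach to crystalline local systems}, Invent. Math. \textbf{236} (2024), 17--164.

\bibitem[GY24]{GY24}
H.~Guo and Z.~Yang, \emph{Pointwise criteria of $p$-adic local systems}, Preprint, arXiv:2409.19742 (2024).

\bibitem[Har13]{Har13}
U.~Hartl, \emph{On a conjecture of Rapoport and Zink}, Invent. Math. \textbf{193} (2013), 627--696.

\bibitem[Ked07]{Ked07}
K.~S. Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals, I: Unipotence and logarithmic extensions}, Compos. Math. \textbf{143} (2007), 1164--1212.

\bibitem[Kim15]{Kim15}
W.~Kim, \emph{The relative Breuil-Kisin classification of $p$-divisible groups and finite flat group schemes}, Int. Math. Res. Not. (2015), no.~17, 8152--8232.

\bibitem[KL15]{KL15}
K.~S. Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).

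\bibitem[Kot92]{Kot92}
R.~Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992), 373--444.

\bibitem[LZ17]{LZ17}
R.~Liu and X.~Zhu, \emph{Rigidity and a Riemann-Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017), 291--343.

\bibitem[Mum72]{Mum72}
D.~Mumford, \emph{An analytic construction of degenerating curves over complete local rings}, Compositio Math. \textbf{24} (1972), 129--174.

\bibitem[Oor01]{Oor01}
F.~Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, Moduli of abelian varieties, Progr. Math., vol.~195, Birkh\"auser, 2001, pp.~417--440.

\bibitem[Pra82]{Pra82}
G.~Prasad, \emph{Elementary proof of a theorem of Bruhat-Tits-Rousseau and of a theorem of Tits}, Bull. Soc. Math. France \textbf{110} (1982), 197--202.

\bibitem[RZ96]{RZ96}
M.~Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Annals of Mathematics Studies, vol.~141, Princeton University Press, 1996.

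\bibitem[Sch13]{Sch13}
P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013), e1; corrigendum, \textbf{4} (2016), e6.

\bibitem[Shi18]{Shi18}
K.~Shimizu, \emph{Constancy of generalized Hodge-Tate weights of a local system}, Compos. Math. \textbf{154} (2018), 2606--2642.

\bibitem[SW20]{SW20}
P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Annals of Mathematics Studies, vol.~207, Princeton University Press, 2020.

\bibitem[Van24]{Van24}
A.~Vanhaecke, \emph{Cohomologie de syst\`emes locaux $p$-adiques sur les rev\^etements du demi-plan de Drinfeld}, Preprint, arXiv:2405.10048 (2024).

\end{thebibliography}

\end{document}
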